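\documentclass[10pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\g}{\mathfrak g}
\newcommand{\lsp}{\mathfrak{sp}}

\title{Large Galois images for abelian varieties of small Faltings height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
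We construct principally polarised abelian varieties over $\Q$, of arbitrarily large dimension $g$, whose adelic Galois representation has open image in $\GSp_{2g}(\widehat\Z)$ and whose Faltings height is at most $Cg$, for an absolute constant $C$. They are isogenous to Prym varieties attached to a Golod--Shafarevich tower of covers of the projective line. A local condition at $2$ controls the height, and finitely many congruences, independent of $g$, control the Galois image.
\end{abstract}

\section*{Introduction}

Let $A$ be an abelian variety of dimension $g$ over $\Q$. We ask how small the Faltings height of $A$ can be when the Galois action on its torsion points is large.

To fix the terms, let $\omega_1,\dots,\omega_g$ be a basis of the invariant differentials of the N\'eron model of $A$ over $\Z$, and put $\alpha=\omega_1\wedge\dots\wedge\omega_g$. The Faltings height of $A$ is
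\[
h(A)=-\frac12\log\left(2^{-g}\left|\int_{A(\CC)}\alpha\wedge\overline\alpha\right|\right).
\]
It is at least the stable Faltings height, and the other normalisations in use change it by a constant multiple of $g$. If $A$ is principally polarised, the action of $G_\Q=\mathrm{Gal}(\overline\Q/\Q)$ on the torsion points gives a representation
\[
\rho_A:G_\Q\longrightarrow \GSp_{2g}(\widehat\Z).
\]
When $\rho_A$ has open image, $\End_{\overline\Q}(A)=\Z$, so $A$ is absolutely simple.

Faltings \cite{Fal} proved that, in each dimension, only finitely many abelian varieties over $\Q$ have bounded height. Bost \cite{Bost1} proved that $h(A)/g$ is bounded below by an absolute constant. It is then natural to ask whether $h(A)/g$ tends to infinity with $g$ once products are excluded. Powers of an elliptic curve have height $O(g)$, and so do its Weil restrictions from the layers of an infinite class field tower, but these are geometrically products. Familiar families of Jacobians have larger height. For instance $J_0(p)$ has height of order $g\log g$ (cf.~\cite{JK}).

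Venkatesh asked the corresponding question for conductors of curves: can the logarithm of the conductor be $O(g)$? Keller and Pagano \cite{KP} recently showed that it can, by constructing Golod--Shafarevich towers of arithmetic surfaces. Their curves are Galois covers of a fixed curve, so the Jacobians are far from simple. In the other direction, there are criteria and constructions giving large Galois image in high dimension (cf.~\cite{Hall}, \cite{AD}), but they do not give heights linear in $g$. We know of no earlier sequence of absolutely simple abelian varieties over $\Q$ with $g\to\infty$ and $h(A)=o(g\log g)$.

\bigskip

We show that linear growth is possible, even with open Galois image.

\begin{thm}\label{thm:main}
There exist a constant $C$ and a finite set of primes $S$ with the following property. For infinitely many integers $g$, there is a principally polarised abelian variety $A$ of dimension $g$ over $\Q$, with good reduction outside $S$, such that
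\[
h(A)\le Cg\qquad\text{and}\qquad \rho_A(G_\Q)\text{ is open in }\GSp_{2g}(\widehat\Z).
\]
\end{thm}

In particular, $h(A)/\dim A$ is bounded on an infinite set of absolutely simple abelian varieties over $\Q$, so Faltings' finiteness theorem has no analogue for this ratio. A more precise statement is Theorem~\ref{thm:refined}. We obtain infinitely many dimensions and not all of them, and we do not claim that $A$ is a Jacobian (cf.~Remark~\ref{rem:limits}).

\bigskip

The proof has two parts. The first is a bound for the height of the Jacobian of a cover of $\PP^1$ that splits on a fixed neighbourhood of $\infty$ at every place of $\Q$. The N\'eron differentials of such a cover have integral Taylor expansions, and so the lattice they form cannot have small covolume. The second is the construction of families of Prym varieties of such covers, whose $2$-adic monodromy groups are pro-$2$ and Zariski dense in $\GSp_{2g}$. Since the groups are pro-$2$, one specialisation preserves the monodromy of all the families at once.

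Section~\ref{sec:1} fixes notation and recalls the results we use. In Section~\ref{sec:2} we prove the height bound and construct a tower of covers to which it applies. In Section~\ref{sec:3} we compute the monodromy of the families and give the congruences for the specialisation. To avoid extra endomorphisms, we need the Galois group of the tower to have absolutely irreducible representations over $\Q$ of unbounded degree. This is Proposition~\ref{pr:reps}, whose proof is a counting argument deferred to Section~\ref{sec:5}. The main theorem is deduced in Section~\ref{sec:4}.

\medskip

Our tower is a variant of those of Keller--Pagano \cite{KP} and Chenal \cite{Chenal}. The idea of taking $2r$ rational branch points with only $o(r)$ bad primes is theirs, and we kill the Galois action on a pro-$2$ fundamental group as Chenal does. We replace their integral models at $2$ by Harbater's patching \cite{Harbater}, with branch points in close pairs as in \cite{Pop}. The height bound is an elementary instance of Bost's slope method \cite{Bost2}. The use of a Frattini quotient to specialise an $\ell$-adic representation is Serre's \cite[\S10.6]{Serre}. Big monodromy for isotypic parts of Jacobians is studied in \cite{LLS} for covers of a varying curve of large genus. In our families only one branch point moves, and we argue directly.

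\section{Geometric preliminaries}\label{sec:1}

\subsection{Covers of the projective line}

Let $F$ be a field of characteristic $0$, and let $B\subset F$ be a non-empty finite set. We write $\Pi_B$ for the maximal pro-$2$ quotient of $\pi_1(\PP^1_{\overline F}\setminus B,\infty)$. It is a free pro-$2$ group of rank $|B|-1$. As the base point is rational, $G_F$ acts on it.

A \emph{split $2$-cover} over $F$, with branch set in $B$, is a finite morphism $f:Z\to\PP^1_F$ from a smooth projective geometrically connected curve, with the following properties: $f$ is \'etale outside $B$, its geometric monodromy group is a $2$-group, and all points of $f^{-1}(\infty)$ are rational. The last condition makes the arithmetic and geometric monodromy groups equal.

\begin{lm}\label{lm:action}
Let $f:Z\to\PP^1_F$ be a split $2$-cover with branch set in $B$.
\begin{enumerate}
\item The group $G_F$ acts trivially on the Frattini quotient of $\Pi_B$. It acts on $\Pi_B$ and on the Tate module $T_2\Jac(Z)$ through pro-$2$ groups.
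\item If $F=\Q$ and $B\subset\Z$, both actions are unramified at every odd prime modulo which the elements of $B$ are distinct.
\end{enumerate}
\end{lm}

\begin{proof}
The quadratic characters of $\Pi_B$ correspond to the curves $y^2=\prod_{a\in I}(x-a)$, with $I\subset B$ of even size. These are defined over $F$, so $G_F$ acts trivially on the Frattini quotient. The automorphisms of a finitely generated pro-$2$ group with this property form a pro-$2$ group. Assertion~2 for $\Pi_B$ is Grothendieck's specialisation theorem for the prime-to-$p$ fundamental group \cite[Exp.~XIII]{SGA1}.

A point of $f^{-1}(\infty)$ identifies the geometric pro-$2$ fundamental group of $Z\setminus f^{-1}(B)$ with a $G_F$-stable open subgroup of $\Pi_B$. The module $T_2\Jac(Z)$ is an equivariant quotient of this subgroup, which gives the remaining assertions.
\end{proof}

Suppose that $\pi:\Pi_B\to\Gamma$ is a continuous surjection with $\pi\circ\sigma=\pi$ for all $\sigma\in G_F$. Then $\pi$ extends to $\pi_1(\PP^1_F\setminus B,\infty)=\pi_1(\PP^1_{\overline F}\setminus B,\infty)\rtimes G_F$, trivially on $G_F$. So each open subgroup $T\subset\Gamma$ defines a split $2$-cover $Y_T\to\PP^1_F$, whose fibre at $\infty$ is $\Gamma/T$.

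\subsection{Heights, Prym varieties and Galois images}

The height is additive in products. If $\varphi:A\to A'$ is an isogeny over $\Q$, then $\varphi^*$ maps N\'eron differentials to N\'eron differentials, and therefore
\begin{equation}\label{eq:isogeny}
h(A')\le h(A)+\tfrac12\log\deg\varphi.
\end{equation}
Bost's theorem (\cite{Bost1}; see also the appendix of \cite{GR}) gives an absolute constant $c_0>0$ such that
\begin{equation}\label{eq:bost}
h(A)\ge -c_0\dim A.
\end{equation}

\begin{lm}\label{lm:prym}
Let $\nu:Z\to Y$ be a double cover of smooth projective geometrically connected curves over $\Q$, with involution $\iota$, and let $P=(1-\iota)\Jac(Z)$ be its Prym variety. Assume that $G_\Q$ acts on $P[2]$ through a $2$-group. Then $P$ is isogenous over $\Q$ to a principally polarised abelian variety $A$ with
\[
h(A)\le h(\Jac(Z))+(c_0+2\log2)\,g(Z).
\]
\end{lm}

\begin{proof}
The kernel of the isogeny $(1-\iota,\nu_*):\Jac(Z)\to P\times\Jac(Y)$ is killed by $2$. By \eqref{eq:isogeny} and \eqref{eq:bost},
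\[
h(P)\le h(\Jac(Z))+(c_0+\log2)\,g(Z).
\]
The polarisation induced on $P$ has kernel $K=P\cap\nu^*\Jac(Y)$. The involution acts on $K$ both as $1$ and as $-1$, so $K\subset P[2]$. The group $K$ carries a non-degenerate Galois invariant alternating pairing with values in $\{\pm1\}$. A $2$-group acting on a non-zero $\F_2$-vector space fixes a non-zero vector, so by induction $K$ has a Galois stable maximal isotropic subgroup $K_0$. The polarisation descends to a principal polarisation of $A=P/K_0$ (cf.~\cite[\S23]{Mumford}). We conclude by \eqref{eq:isogeny}.
\end{proof}

It will be enough to control the Galois image at one prime.

\begin{pr}[\cite{LP}, \cite{CM}]\label{pr:adelic}
Let $A$ be a principally polarised abelian variety of dimension $g$ over $\Q$. If the image of $G_\Q$ on $T_\ell A$ is Zariski dense in $\GSp_{2g}$ for one prime $\ell$, then $\rho_A$ has open image.
\end{pr}

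Indeed, the Mumford--Tate group is then $\GSp_{2g}$, and the Mumford--Tate conjecture holds at $\ell$, hence at every prime by Larsen--Pink \cite{LP}. The Hodge structure is Hodge-maximal, so the adelic image is open by Cadoret--Moonen \cite{CM}.

\section{Local conditions at $2$}\label{sec:2}

We use the parameter $u=1/(4x)$ at $\infty$. Let $f:Z\to\PP^1_\Q$ be a split $2$-cover with branch set in $B\subset\Z$. Since $\prod_{a\in B}(1-4au)$ is a unit of $\Z[[u]]$, the pull-back of $f$ to $\Spec\Z_p[[u]][1/p]$ is finite \'etale for every prime $p$.

\begin{defn}
We say that $f$ is \emph{bounded at $p$} if this pull-back is a trivial cover.
\end{defn}

Equivalently, every function on $Z$ that is regular outside $f^{-1}(B\cup\{0\})$ has, at every point of $f^{-1}(\infty)$, a Taylor expansion in $\Q[[u]]$ with $p$-adically bounded coefficients. The property passes to subcovers and to fibre products.

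\begin{lm}\label{lm:odd}
The cover $f$ is bounded at every odd prime $p$.
\end{lm}

\begin{proof}
The monodromy group is a $2$-group, so the pull-back is tamely ramified along the regular divisor $p=0$ of $\Spec\Z_p[[u]]$. By Abhyankar's lemma \cite[Exp.~XIII, \S5]{SGA1}, it extends to a finite \'etale cover of $\mathcal O_L[[u]]$ for some finite extension $L/\Q_p$. This ring is complete local, so the cover becomes trivial after an unramified extension of $L$. The Taylor expansions above then lie in $\mathcal O_L[[u]][1/p]$.
\end{proof}

\begin{pr}\label{pr:height}
Let $f:Z\to\PP^1_\Q$ be a split $2$-cover with branch set in $B\subset\Z\cap[1,H]$, and put $k=|B|$. If $f$ is bounded at $2$, then
\[
h(\Jac(Z))\le g(Z)\left(k\log(4H)+\tfrac12\log k\right).
\]
\end{pr}

\begin{proof}
Let $d=\deg f$, let $\mathcal J$ be the N\'eron model of $J=\Jac(Z)$, and let $\Lambda$ be its lattice of invariant differentials. An Abel--Jacobi map over $\Q$ identifies $\Lambda\otimes\Q$ with $H^0(Z,\Omega^1)$. For a holomorphic differential $\omega$ and $Q\in f^{-1}(\infty)$, write the expansion of $\omega$ at $Q$ as
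\[
\omega=\sum_{j\ge0}a_j(Q,\omega)\,u^j\,du.
\]

We first show that $a_j(Q,\omega)\in\Z$ for $\omega\in\Lambda$. Let $p$ be any prime. By hypothesis or by Lemma~\ref{lm:odd}, the series $\omega/du$ lies in $\Z_p[[u]][1/p]$. Moreover, expansion at $Q$ gives a point of $Z$, hence of $J$, over the fraction field of the discrete valuation ring $R=\Z_p[[u]]_{(p)}$. The ring $R$ has uniformiser $p$, and its residue field $\F_p((u))$ is separable over $\F_p$. N\'eron models commute with such extensions \cite[\S7.2, Theorem~1]{BLR}, so this point extends to $\Spec R\to\mathcal J$. We pull back $\omega$ along this morphism and contract with the derivation $d/du$ of $R$. This gives $\omega/du\in R$, and hence
\[
\omega/du\in R\cap\Z_p[[u]][1/p]=\Z_p[[u]].
\]

By the Riemann--Hurwitz formula, $2g(Z)-2<kd$. So a non-zero holomorphic differential cannot vanish to order $k$ at all $d$ points of $f^{-1}(\infty)$, and the map
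\[
\Lambda\longrightarrow\Z^{kd},\qquad\omega\longmapsto\bigl(a_j(Q,\omega)\bigr)_{Q,\ 0\le j<k},
\]
is injective. Let $M$ be its matrix in a basis $(\omega_i)$ of $\Lambda$. Then $\det(M^tM)$ is a positive integer.

Put $\eta=1/(4H)$. The complex disc $|u|<\eta$ contains no branch point, so its inverse image consists of $d$ disjoint discs. For $\omega\in\Lambda\otimes\CC$ we get
\[
\frac i2\int_{Z(\CC)}\omega\wedge\overline\omega\ \ge\ \sum_Q\sum_{j\ge0}\frac{\pi\eta^{2j+2}}{j+1}\,|a_j(Q,\omega)|^2\ \ge\ \frac{\eta^{2k}}k\sum_Q\sum_{j<k}|a_j(Q,\omega)|^2.
\]
So the Gram matrix $G$ of the basis $(\omega_i)$, for the Hermitian form on the left, satisfies
\[
\det G\ge(\eta^{2k}/k)^{g(Z)}\det(M^tM)\ge(\eta^{2k}/k)^{g(Z)}.
\]
Finally, $h(J)=-\frac12\log\det G$ by Riemann's bilinear relations.
\end{proof}

We now construct many covers that are bounded at $2$. In this paper, a pro-$2$ group is called \emph{Golod--Shafarevich} if it has a presentation with $r\ge3$ generators and fewer than $r^2/4$ relators, all lying in the Frattini subgroup of the free pro-$2$ group.

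Let $r$ be a power of $2$, and let $m$ be the number of primes up to $9r$. Since $m=o(r)$, we can fix $r$ once and for all so that
\begin{equation}\label{eq:r}
r+2r(m+1)<r^2/4.
\end{equation}
Put $\Sigma=\{1,\dots,r\}\cup\{8r+1,\dots,9r\}$.

\begin{pr}\label{pr:tower}
There is a continuous surjection $\pi:\Pi_\Sigma\to\Gamma$ onto a Golod--Shafarevich pro-$2$ group such that:
\begin{enumerate}
\item $\pi\circ\sigma=\pi$ for all $\sigma\in G_\Q$;
\item the image of every inertia group has order at most $2$;
\item for every open subgroup $T\subset\Gamma$, the cover $Y_T\to\PP^1_\Q$ is bounded at $2$.
\end{enumerate}
\end{pr}

\begin{proof}
Fix an embedding of $\overline\Q$ in $\CC_2$, with absolute value $|\cdot|$. The closed discs $D_i=\{|x-i|\le|r|\}$, for $1\le i\le r$, are pairwise disjoint. Let
\[
\Omega=\{x\in\PP^1:\ |x-i|\ge|r|\text{ for }1\le i\le r\}.
\]
This affinoid contains the disc $|u|\le1$. The double cover
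\[
C_i:\quad y^2=1-\frac{8r}{x-i}
\]
is branched at $i$ and $i+8r$. It is trivial over $\Omega$, because there $|8r/(x-i)|\le|8|$ and the binomial series for the square root converges.

Let $\mathcal F$ be the pro-$2$ group $\langle s_1,\dots,s_r\mid s_1^2,\dots,s_r^2\rangle$, and let $G$ be a finite quotient of $\mathcal F$ in which no $s_i$ is trivial. Glue the trivial $G$-cover of $\Omega$ to the covers $\Ind_{\langle s_i\rangle}^G(C_i|_{D_i})$ along the circles $\Omega\cap D_i$. The result is connected, as the $s_i$ generate $G$, and it is algebraic by rigid GAGA (cf.~\cite{Harbater}, \cite{Liu}). It gives a surjection $\Pi_\Sigma\to G$ whose inertia groups have order at most $2$ and whose cover is trivial over $\Omega$. The surjections with these two properties form non-empty finite sets, which form an inverse system as $G$ varies. We obtain a surjection $\theta:\Pi_\Sigma\to\mathcal F$ whose finite quotients all have these properties.

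By Lemma~\ref{lm:action}, $G_\Q$ acts on $\Pi_\Sigma$ through the Galois group of a pro-$2$ extension unramified at the primes greater than $9r$. Its quadratic subfields lie in $\Q(\sqrt{-1},\sqrt p:p\le9r)$. So this Galois group is generated by $m+1$ elements $\sigma_0,\dots,\sigma_m$. Let $\gamma_1,\dots,\gamma_{2r-1}$ generate $\Pi_\Sigma$. Define $\Gamma$ as the quotient of $\mathcal F$ by the relators
\[
\theta\bigl(\sigma_j(\gamma_i)\gamma_i^{-1}\bigr)\qquad(0\le j\le m,\ 1\le i\le 2r-1),
\]
and let $\pi$ be induced by $\theta$. These relators lie in the Frattini subgroup by Lemma~\ref{lm:action}, so $\Gamma$ is Golod--Shafarevich by \eqref{eq:r}.

The homomorphisms $\pi\circ\sigma_j$ and $\pi$ agree on generators, which gives~1. Property~2 is inherited from $\theta$. Finally, $Y_T$ is trivial over the disc $|u|\le1$ in $\CC_2$. So the relevant Taylor expansions converge on this disc, which gives~3.
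\end{proof}

\section{Local conditions at auxiliary primes}\label{sec:3}

We keep $r$, $\Sigma$ and $\Gamma$ as in Proposition~\ref{pr:tower}.

\begin{defn}
An \emph{irreducible pair of degree $n$} in a pro-$2$ group consists of an open subgroup $T$ of index $n>1$ and a continuous character $\varepsilon:T\to\{\pm1\}$ whose induction to the whole group is irreducible over $\CC$.
\end{defn}

The next result is proved in Section~\ref{sec:5}.

\begin{pr}\label{pr:reps}
Every Golod--Shafarevich pro-$2$ group has irreducible pairs of arbitrarily large degree.
\end{pr}

Put $c_i=9r+i$ for $1\le i\le7$, and set
\[
B_0=\Sigma\cup\{c_1,\dots,c_7\},\qquad U=\mathbb A^1_\Q\setminus B_0,\qquad b_t(x)=(x-t)\prod_{i=1}^7(x-c_i).
\]
Let $(T,\varepsilon)$ be an irreducible pair of degree $n$ in $\Gamma$. The function field of $Y_{\ker\varepsilon}$ is $\Q(Y_T)(\sqrt\phi)$ for some function $\phi$. For a point $t$ of $U$, let $Z_t\to Y_T$ be the double cover obtained by adjoining $\sqrt{\phi\,b_t(x)}$, and let $P_t$ be its Prym variety. The branch points on $\PP^1$ stay distinct as $t$ varies in $U$, so the $P_t$ form an abelian scheme over $U$. We write $g$ for its relative dimension.

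The curve $Z_t$ is a quotient of the fibre product over $\PP^1$ of $Y_{\ker\varepsilon}$ and $y^2=b_t(x)$. These two covers have disjoint branch loci, and $b_t$ is monic of even degree. So $Z_t\to\PP^1$ is a split $2$-cover of degree $2n$, with branch set in $B_0\cup\{t\}$.

Fix distinct primes $q_a>9r+7$, one for each $a\in B_0$. The main result of this section is the following.

\begin{thm}\label{thm:special}
Let $t$ be an integer such that
\begin{equation}\label{eq:cong}
t\equiv a+q_a\pmod{q_a^2}\qquad\text{for all }a\in B_0.
\end{equation}
Then for every irreducible pair of degree $n$ in $\Gamma$ we have $g\ge3n$, and the image of $G_\Q$ on $T_2P_t$ is Zariski dense in $\GSp_{2g}$.
\end{thm}

We first compute the geometric monodromy. For a complex symplectic space $V$, we identify $\lsp(V)$ with $\mathrm{Sym}^2V$ by letting $x^2$ act as $v\mapsto\langle v,x\rangle x$. Then $[N,xy]=(Nx)y+x(Ny)$ for $N\in\lsp(V)$. The following lemma is well known.

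\begin{lm}\label{lm:squares}
Let $X$ be a spanning subset of $V$. Join $x,y\in X$ by an edge when $\langle x,y\rangle\ne0$. If this graph is connected, then the elements $x^2$, for $x\in X$, generate the Lie algebra $\lsp(V)$.
\end{lm}

\begin{proof}
Let $\mathfrak h$ be the Lie algebra they generate. If $x$ and $y$ are adjacent, then $[x^2,y^2]=2\langle y,x\rangle xy$, so $xy\in\mathfrak h$. If moreover $zx\in\mathfrak h$ for some $z\in X$, then
\[
[y^2,zx]=\langle z,y\rangle xy+\langle x,y\rangle zy
\]
shows that $zy\in\mathfrak h$. By induction along paths, $\mathfrak h$ contains all products of two elements of $X$.
\end{proof}

\begin{pr}\label{pr:monodromy}
We have $g\ge3n$, and the image of $\pi_1(U(\CC))$ on $H^1(P_t(\CC),\CC)$ is Zariski dense in $\Sp_{2g}$.
\end{pr}

\begin{proof}
Let $W$ be the complex representation $\Ind_T^\Gamma\varepsilon$. It acts by signed permutation matrices, so it preserves a non-degenerate symmetric bilinear form $(\ ,\ )$. Let $\mathcal W$ be the corresponding local system on $\CC\setminus B_0$, twisted by the quadratic character attached to $\prod_i(x-c_i)$. Let $\mathcal L_t$ be the rank one local system attached to $\sqrt{x-t}$. Then
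\[
H^1(P_t(\CC),\CC)=H^1\bigl(\PP^1(\CC),j_*(\mathcal W\otimes\mathcal L_t)\bigr),
\]
where $j$ is the inclusion of $\CC\setminus(B_0\cup\{t\})$. As $t$ varies, these spaces form the middle convolution $\mathrm{MC}_{-1}(\mathcal W)$ of Katz \cite{Katz}.

Put $s=|B_0|$. Choose standard loops around the points of $B_0$, the first seven around the $c_i$, and let $A_1,\dots,A_s$ be their monodromy operators on $W$. We have $A_k=-1$ for $k\le7$, and $A_k^2=1$ for all $k$ by Proposition~\ref{pr:tower}. So $p_k=(1-A_k)/2$ is the orthogonal projection onto a non-degenerate subspace $W_k$. Since $W$ is irreducible, the $p_k$ generate the algebra $\End(W)$. The local system $\mathcal W\otimes\mathcal L_t$ is irreducible, non-trivial and unramified at $\infty$. The Euler characteristic formula therefore gives
\[
2g=-2n+8n+\sum_{k>7}\dim W_k\ \ge\ 6n.
\]

We use the description of the middle convolution by Dettweiler and Reiter \cite{DR}. Let $B_k$ be the operator on $W^s$ which is the identity outside its $k$-th block row, that row being
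\[
(1-A_1,\ \dots,\ 1-A_{k-1},\ -A_k,\ A_{k+1}-1,\ \dots,\ A_s-1).
\]
The monodromy group of $\mathrm{MC}_{-1}(\mathcal W)$ is generated by the $B_k$, acting on the quotient $V$ of $W^s$ by $\bigoplus_k\ker(A_k-1)+\bigcap_k\ker(B_k-1)$.

We rewrite this as follows. Dividing by the first subspace gives $\bigoplus_kW_k$. Let $\delta_k$ be the inclusion of $W_k$, and define an alternating form by
\[
\langle\delta_jv,\delta_kw\rangle=\mathrm{sgn}(k-j)\,(v,w).
\]
On $\bigoplus_kW_k$ we have $B_k=1+2N_k$, where
\[
N_k\Bigl(\sum_j\delta_jv_j\Bigr)=\delta_kp_k\Bigl(\sum_{j<k}v_j-\sum_{j>k}v_j\Bigr).
\]
The image of $\bigcap_k\ker(B_k-1)$ is $\bigcap_k\ker N_k$, which is the radical of the form. So $V$ is symplectic, and $N_k=\sum_e(\delta_ke)^2$ in $\lsp(V)$, where $e$ runs over an orthonormal basis of $W_k$. As $N_k^2=0$, the Lie algebra $\g$ of the Zariski closure of the monodromy group contains every $N_k$. We prove that $\g=\lsp(V)$ in three steps.

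\smallskip\noindent\textbf{Step 1.}
Let $E$ have basis $\xi_1,\dots,\xi_6$, with $\langle\xi_j,\xi_k\rangle=\mathrm{sgn}(k-j)$. This form has Pfaffian $1$. So $w\otimes\xi_k\mapsto\delta_kw$ embeds $W\otimes E$ in $V$ as a non-degenerate subspace. We extend operators on $W\otimes E$ by zero on its orthogonal complement. For $k\le6$ we have $N_k=1\otimes\xi_k^2$, so $1\otimes\lsp(E)\subset\g$ by Lemma~\ref{lm:squares}. As $\lsp(E)$ is simple, we obtain:
\begin{itemize}
\item[$(*)$] if $X\in\End(W)$ is symmetric and $X\otimes\zeta\in\g$ for one non-zero $\zeta\in\lsp(E)$, then $X\otimes\lsp(E)\subset\g$.
\end{itemize}

\noindent\textbf{Step 2.}
Let $k>1$ and $w\in W_k$. Then $N_1\delta_kw=-\delta_1w$ and $N_1\delta_1w=0$. Hence
\[
[N_1,[N_1,N_k]]=2\sum_e(\delta_1e)^2=2\,p_k\otimes\xi_1^2,
\]
with $e$ as above. By $(*)$, we get $p_k\otimes\lsp(E)\subset\g$.

Write $E=L\oplus L^*$ with $L$ and $L^*$ Lagrangian, and let $e_{ij}$, for $1\le i,j\le3$, be the matrix units of $\mathfrak{gl}(L)\subset\lsp(E)$. In the same way $\mathfrak{gl}(W\otimes L)\subset\lsp(W\otimes E)$. So $X\otimes e_{ij}$ is an element of $\lsp(W\otimes E)$ for every $X\in\End(W)$, and for symmetric $X$ this agrees with the notation of Step~1. Let
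\[
\mathfrak a=\{X\in\End(W):\ X\otimes e_{ij}\in\g\text{ for all }i\ne j\}.
\]
This subspace contains $1$ and the $p_k$. It is closed under multiplication, because
\[
[X\otimes e_{il},X'\otimes e_{lj}]=XX'\otimes e_{ij}\qquad(i,j,l\text{ distinct}).
\]
So $\mathfrak a=\End(W)$. Applying $(*)$ to the symmetric operator $v\mapsto(v,w)w$, we find that $(\delta_1w)^2\in\g$ for every $w\in W$.

\smallskip\noindent\textbf{Step 3.}
For $k>1$ and $w\in W_k$ we have $N_k\delta_1w=\delta_kw$ and $N_k\delta_kw=0$. Hence
\[
[N_k,[N_k,(\delta_1w)^2]]=2(\delta_kw)^2\in\g.
\]
The vectors $\delta_kw$, for $1\le k\le s$ and $0\ne w\in W_k$, span $V$. Their graph is connected, because $W_1=W_2=W$ and any two non-zero vectors of $W$ are both non-orthogonal to a suitable third. Lemma~\ref{lm:squares} gives $\g=\lsp(V)$.

The monodromy group preserves the polarisation of $P_t$. By dimension, it is Zariski dense in the corresponding symplectic group.
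\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
Let $\mathcal G$ be the image of the arithmetic fundamental group $\pi_1(U)$ on the $2$-adic Tate module of the family. It is Zariski dense in $\GSp_{2g}$, by Proposition~\ref{pr:monodromy} and because the multiplier is the cyclotomic character. It is a pro-$2$ group, by Lemma~\ref{lm:action} applied over the function field of $U$.

For $a,a'\in B_0$, the congruences \eqref{eq:cong} show that $v_{q_a}(t-a')$ is $1$ if $a'=a$ and $0$ otherwise. In particular $t\in U(\Q)$. The image of $G_\Q$ on $T_2P_t$ is a closed subgroup of $\mathcal G$, and we claim that it is all of $\mathcal G$.

If not, it lies in the kernel of a non-trivial quadratic character $\chi$ of $\mathcal G$. Let $\tau$ be the coordinate on $U$. Then $\chi$ is obtained by adjoining the square root of a function
\[
D\prod_{a\in I}(\tau-a),\qquad D\in\Q^\times,\quad I\subset B_0,
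\]
whose value at $\tau=t$ is a square. The set $I$ is non-empty, since otherwise $\chi$ would be trivial. Choose $a\in I$. Then $v_{q_a}(D)$ is odd.

Now specialise at $\tau=0$. As $q_a$ divides no element of $B_0$, the character $\chi$ specialises to a character of $G_\Q$ ramified at $q_a$. This character factors through the action on $T_2P_0$. But the elements of $B_0\cup\{0\}$ are distinct modulo $q_a$, so that action is unramified at $q_a$ by Lemma~\ref{lm:action}. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:4}

We combine Sections~\ref{sec:2} and~\ref{sec:3} to prove the following more precise form of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:refined}
There is an absolute constant $c$ with the following property. Let $t$ be a positive integer satisfying \eqref{eq:cong}, and let $(T,\varepsilon)$ be an irreducible pair of degree $n$ in $\Gamma$. Then $P_t$ is isogenous over $\Q$ to a principally polarised abelian variety $A$, of dimension $g\ge3n$, such that:
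\begin{enumerate}
\item $h(A)\le c\,g\log t$;
\item $\rho_A$ has open image in $\GSp_{2g}(\widehat\Z)$;
\item $A$ has good reduction at every prime $p>9r+7$ not dividing $\prod_{a\in B_0}(t-a)$.
\end{enumerate}
\end{thm}

\begin{proof}
The congruences force $t>9r+7$. So $Z_t\to\PP^1$ has branch set in $B_0\cup\{t\}\subset[1,t]$, a set with $k=2r+8$ elements.

We have $x^{-8}b_t(x)=(1-4tu)\prod_i(1-4c_iu)$, and $\sqrt{1-4u}\in\Z[[u]]$. Hence the cover $y^2=b_t(x)$ is bounded at $2$. So is $Y_{\ker\varepsilon}$, by Proposition~\ref{pr:tower}, and therefore so is $Z_t$.

By Lemma~\ref{lm:action}, $G_\Q$ acts on $P_t[2]$ through a $2$-group. Lemma~\ref{lm:prym} and Proposition~\ref{pr:height} give a principally polarised $A$, isogenous to $P_t$, with
\[
h(A)\le g(Z_t)\left(k\log(4t)+\tfrac12\log k+c_0+2\log2\right).
\]
The Riemann--Hurwitz formula and Theorem~\ref{thm:special} give $g(Z_t)\le kn\le kg/3$. As $k$ is an absolute constant, this proves~1. Assertion~2 follows from Theorem~\ref{thm:special} and Proposition~\ref{pr:adelic}. Assertion~3 follows from Lemma~\ref{lm:action} and the N\'eron--Ogg--Shafarevich criterion.
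\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the Chinese Remainder Theorem, we can fix one positive integer $t$ satisfying \eqref{eq:cong}. By Proposition~\ref{pr:reps}, $\Gamma$ has irreducible pairs of arbitrarily large degree. We apply Theorem~\ref{thm:refined} to each of them, and take $C=c\log t$.
\end{proof}

\begin{rmk}\label{rem:limits}
The constant $C$ is effective but very large, since \eqref{eq:r} requires a large $r$; the value $r=2^{130}$ will do. The proof does not control the gaps between the dimensions that occur. The image of $\rho_A$ is open but is not the whole group, since its reduction modulo $2$ is a $2$-group. We do not know whether Theorem~\ref{thm:main} holds with $A$ a Jacobian.
\end{rmk}

\section{Counting rational characters of $2$-groups}\label{sec:5}

It remains to prove Proposition~\ref{pr:reps}. For a finite or pro-$2$ group $G$, let $\mathcal R(G)$ be the set of irreducible continuous complex characters of $G$ which take rational values and have Frobenius--Schur indicator $1$. We need two lemmas. The first goes back to Roquette \cite{Roquette}.

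\begin{lm}\label{lm:monomial}
Let $G$ be a finite $2$-group. Every $\chi\in\mathcal R(G)$ is induced from a character $T\to\{\pm1\}$ of a subgroup $T$.
\end{lm}

\begin{lm}\label{lm:count}
Let $G$ be a finite $2$-group and let $E$ be an elementary abelian subgroup. Then
\[
|E|\le|\mathcal R(G)|\cdot[G:E]^2.
\]
\end{lm}

We first deduce the proposition, and then prove the lemmas.

\begin{proof}[Proof of Proposition~\ref{pr:reps}]
Let $\Gamma$ be Golod--Shafarevich, with $r\ge3$ generators and $r'<r^2/4$ relators. Being finitely generated, it has only finitely many pairs $(T,\varepsilon)$ of each degree. By Lemma~\ref{lm:monomial}, it is enough to show that $\mathcal R(\Gamma)$ is infinite. Suppose that it is finite.

Let $I$ be the augmentation ideal of $\F_2[[\Gamma]]$, and let $\Gamma_n=\{\gamma:\gamma-1\in I^n\}$ be the Zassenhaus filtration. These subgroups are open and normal, and $\Gamma_n/\Gamma_{2n}$ is elementary abelian. Lemma~\ref{lm:count}, applied to $G=\Gamma/\Gamma_{2n}$ and $E=\Gamma_n/\Gamma_{2n}$, gives
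\[
[\Gamma:\Gamma_{2n}]\le|\mathcal R(\Gamma)|\cdot[\Gamma:\Gamma_n]^3.
\]
Hence $\log[\Gamma:\Gamma_{2^j}]=O(3^j)$, and so $d_n=\dim_{\F_2}\Gamma_n/\Gamma_{n+1}$ is $O(n^2)$. By Jennings' theorem (cf.~\cite[Chapters~11--12]{DDMS}),
\[
H(z):=\sum_{n\ge0}\dim(I^n/I^{n+1})\,z^n=\prod_{n\ge1}(1+z^n)^{d_n}.
\]
This series therefore converges for $0<z<1$. At such a point of convergence, the Golod--Shafarevich inequality (cf.~\cite[\S\S2--3]{Ershov}) states that $(1-rz+r'z^2)H(z)\ge1$. At $z=2/r$ the first factor is $4r'/r^2-1<0$, a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:monomial}}

We argue by induction on $|G|$. We may assume that $\chi$ is faithful, so that $G$ has cyclic centre.

Suppose first that $G$ has a normal subgroup $E\simeq(\Z/2\Z)^2$. It is not central, so its centraliser $G_1$ has index $2$. The constituents of $\chi|_E$ are the two characters $\lambda,\lambda'$ that are non-trivial on the central involution in $E$, and $G$ interchanges them. So $\chi$ is induced from the irreducible character $\chi_1$ of $G_1$ on the $\lambda$-eigenspace. As $\chi$ and $\lambda$ are rational valued, so is $\chi_1$. The $\lambda$-eigenspace of a real form of $\chi$ is a real form of $\chi_1$. Thus $\chi_1\in\mathcal R(G_1)$, and the induction hypothesis applies.

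Otherwise every abelian normal subgroup of $G$ is cyclic. Then $G$ is cyclic, generalised quaternion, or dihedral or semidihedral of order at least $16$ \cite[Chapter~5, Theorem~4.10]{Gorenstein}. The faithful irreducible character of $Q_8$ has indicator $-1$. A faithful irreducible character of any other non-cyclic group in this list takes an irrational value $\zeta\pm\zeta^{-1}$, where $\zeta$ is a $2$-power root of unity of order at least $8$. So $G$ is cyclic, and then $\chi$ takes values in $\{\pm1\}$. \hfill$\qed$

\subsection{Proof of Lemma~\ref{lm:count}}

Let $N$ be the number of triples $(x,y,z)\in G^3$ with
\[
x^2\,y^5\,z\,y^{-1}z^{-1}=1.
\]
This is a Demushkin relation, and such solutions were counted with characters by Yamagishi \cite{Yamagishi}. We repeat the short computation.

Let $\varrho$ be an irreducible representation with character $\chi$ and indicator $\nu(\chi)$. The function $\chi^{(5)}(y)=\chi(y^5)$ is a Galois conjugate of $\chi$. By Schur's lemma,
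\[
\frac1{|G|}\sum_x\varrho(x^2)=\frac{\nu(\chi)}{\chi(1)}\,\mathrm{Id},\qquad
\frac1{|G|^2}\sum_{y,z}\varrho(y^5zy^{-1}z^{-1})=\frac{\langle\chi^{(5)},\chi\rangle}{\chi(1)^2}\,\mathrm{Id}.
\]
The characteristic function of the identity element is $|G|^{-1}\sum_\chi\chi(1)\chi$. Therefore
\[
N=|G|^2\sum_{\chi^{(5)}=\chi}\frac{\nu(\chi)}{\chi(1)}.
\]
A character that contributes a positive term is real and satisfies $\chi^{(5)}=\chi$. Since $-1$ and $5$ generate $(\Z/2^j\Z)^\times$ for every $j$, it is rational valued, and so it lies in $\mathcal R(G)$. Thus $N\le|G|^2\,|\mathcal R(G)|$.

On the other hand, every triple in $E^3$ is a solution. Hence $|E|^3\le|G|^2\,|\mathcal R(G)|$, which is the required inequality. \hfill$\qed$

\end{document}
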